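\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\bigA}{\mathcal{A}}
\newcommand{\bigC}{\mathcal{C}}
\newcommand{\bigH}{\mathcal{H}}
\newcommand{\bigK}{\mathcal{K}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\bigV}{\mathcal{V}}
\newcommand{\bigZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Tm}{Theorem}[section]
\newtheorem{Pn}[Tm]{Proposition}
\newtheorem{Cy}[Tm]{Corollary}
\newtheorem{Dn}[Tm]{Definition}
\newtheorem{Rk}[Tm]{Remark}
\numberwithin{equation}{section}

\title[Projections in simple $C^*$-algebras]{Projections in simple $C^*$-algebras via full Cuntz-Krieger dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a simple separable unital $C^*$-algebra in which every non-zero projection is infinite, but which is not purely infinite. To do so we adjoin unitaries between projections, prescribe them on pieces of small rank, and control the resulting algebras by dilating partially defined families to full ones.

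The same construction determines the range of the Murray-von Neumann monoid on simple separable $C^*$-algebras: every countable simple conical monoid occurs. In particular, every countable simple ordered abelian group is the ordered $K_0$-group of a simple stably finite $C^*$-algebra.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Cuntz algebra $\bigO_2$ is infinite in two strong senses. Its non-zero projections are all equivalent, and hence all infinite, and each of its non-zero hereditary subalgebras contains one of them. Following Cuntz \cite{Cuntz}, a simple $C^*$-algebra is \emph{purely infinite} if every non-zero hereditary subalgebra contains an infinite projection. Our first aim is to show that no amount of infiniteness of the projections alone forces a simple $C^*$-algebra to be purely infinite.

For a $C^*$-algebra $A$, let $\bigV(A)$ be the abelian monoid of Murray-von Neumann equivalence classes of projections in matrix algebras over $A$. It records which projections are finite and which can be cancelled. When $A$ is unital, it also determines the ordered group $K_0(A)$.

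\begin{Dn}
An abelian monoid $M$ is \emph{conical} if $x+y=0$ implies $x=y=0$. It is \emph{simple} if for all $x,y\in M$ with $x\neq0$ there are $n\geq1$ and $z\in M$ such that $nx=y+z$.
\end{Dn}

If $A$ is simple and separable, then $\bigV(A)$ is countable, conical and simple. We consider the following two problems, both of which have to our knowledge remained open. Background can be found in \cite{Rordam-book,Rordam-Acta,STW,Toms}.
\begin{enumerate}
\item[(Q1)] Must a simple unital $C^*$-algebra be purely infinite if all of its non-zero projections are infinite?
\item[(Q2)] Which monoids occur as $\bigV(A)$, and which ordered groups occur as $K_0(A)$, for a simple $C^*$-algebra $A$?
\end{enumerate}

The answer to (Q1) is positive when every non-zero hereditary subalgebra contains a non-zero projection, as happens in real rank zero. It is also positive for algebras that absorb the Jiang-Su algebra $\bigZ$ \cite{GJS}. R\o rdam \cite{Rordam-Acta} constructed infinite simple $C^*$-algebras that are not purely infinite (see \cite{KM} for a recent groupoid model), but they contain non-zero finite projections.

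As for (Q2), Elliott \cite{Elliott} realized all countable simple ordered groups that are weakly unperforated. Villadsen \cite{Villadsen} showed that perforation can occur, Elliott and Villadsen \cite{EV} realized the monoid $\{0,2,3,\dots\}$, and Toms \cite{Toms} realized further perforated orders on $\mathbb Z$. In ring theory, Bergman and Dicks \cite{Bergman,BD} realized every conical monoid with an order unit by universally adjoining isomorphisms between projective modules. Ara and Goodearl \cite{AG1,AG2} recast this construction in terms of separated, or colored, graphs and introduced the corresponding full $C^*$-algebras. These are typically far from simple. For recent work on realization in real rank zero, see \cite{ABCPV}.

We answer both questions. Every non-zero countable simple conical monoid is $\bigV(A)$ for a simple separable unital $C^*$-algebra $A$, and $A$ can be chosen to have a non-zero hereditary subalgebra with no non-zero projections (see Theorem \ref{Tm:range}). The monoid $\{0,\infty\}$ gives a negative answer to (Q1) (see Corollary \ref{Cy:infinite}). The positive cones of simple ordered groups give the range of ordered $K_0$ (see Corollary \ref{Cy:K0}). We do not know whether our algebras can be made nuclear, and we do not settle the nuclear versions of these questions.

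Our starting point is an idea of Dor-On and Salomon \cite[Theorem 3.5 and Corollary 5.2]{DS}, who dilate Toeplitz-Cuntz-Krieger families of colored graphs to full Cuntz-Krieger families. A non-zero gap in a family becomes infinite dimensional after inflation, so that it can be filled, and the colors constrain one another only through the vertex algebra. We replace the vertex algebra by a simple $C^*$-algebra $B$, and consider families of unitaries between projections over $B$ that are prescribed on pieces of small rank. The gap left by such a prescription can still be filled (see Proposition \ref{Pn:dilation}). By duality, this keeps the monoid of projections unchanged (see Theorem \ref{Tm:monoid}). On the other hand, one more small prescription suffices to make any given non-zero element full (see Proposition \ref{Pn:full}).

Several other ingredients have well-known antecedents. Reduction to linear pencils goes back to Higman \cite{Higman}, and was applied to loops by Atiyah and Bott \cite{AB}. Our separation argument is of the kind used by Helton, McCullough and Putinar \cite{HMP}, and by Megretski and Treil \cite{MT} in control theory. The small prescribed pieces play the role of the point evaluations in \cite{Goodearl,Villadsen}.

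Section \ref{sec:families} introduces partial families and their dilations. In Section \ref{sec:pencils} we compute the projections in the associated universal algebras, and in Section \ref{sec:simple} we pass to a simple limit. Section \ref{sec:range} constructs the algebra $B$ for a given monoid and derives the main results.

\section{Partial families over a simple $C^*$-algebra}\label{sec:families}

\subsection{Modules, ranks and models}

Let $B$ be a unital $C^*$-algebra. A \emph{$B$-module} will mean a Hilbert module $R=pB^n$ with $p\in M_n(B)$ a projection, and $[R]$ is its class in $K_0(B)$. If $\bigA$ contains $B$ unitally, we also write $R$ for $p\bigA^n$. A \emph{map over $\bigA$} from $R$ to $R'=p'B^n$ is an element of $p'M_n(\bigA)p$, and it is a \emph{$B$-map} if its entries lie in $B$. Given a unital representation $\sigma$ of $B$ on $\bigH$, we put $R(\bigH)=\sigma(p)\bigH^n$, and we suppress $\sigma$ when $B$-maps act on these spaces.

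We write $h>0$ if $h$ is positive and invertible. A map $L$ is \emph{left invertible} if $L^*L>0$. Its \emph{cokernel} is then the range of the projection $1-L(L^*L)^{-1}L^*$, and the isomorphism class of the cokernel is locally constant in $L$.

Tracial states $\tau$ on $B$ are extended to matrices without normalization. For a positive matrix $k$ over $B$, put
\[
d_\tau(k)=\lim_n\tau(k^{1/n})\quad\text{and}\quad d(k)=\sup_\tau d_\tau(k).
\]
Each $d_\tau$ is subadditive, additive on direct sums, and monotone for Cuntz subequivalence $\precsim$. Suppose that $B$ is simple and infinite dimensional. By Glimm's halving lemma, every non-zero hereditary subalgebra contains any finite number of orthogonal, equivalent, non-zero positive elements. It therefore contains positive elements $e$ of norm one with $d(e)$ arbitrarily small.

\begin{Dn}\label{Dn:model}
A \emph{model} for a non-zero conical monoid $M$ is a quadruple $(B,\eps,\bigC,\rho)$ in which
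\begin{enumerate}
\item $B$ is a simple, separable, unital, infinite dimensional $C^*$-algebra with a tracial state, and $\eps>0$;
\item $\bigC$ is a submonoid of $K_0(B)$ that contains every $c$ satisfying $\tau(c)\geq-\eps$ for all tracial states $\tau$;
\item $\rho:\bigC\to M$ is a homomorphism with $\rho(K_0(B)^+)=M$.
\end{enumerate}
\end{Dn}

For example, the Jiang-Su algebra \cite{JS} has $K_0(\bigZ)=\mathbb Z$ with $[1]=1$. It gives a model for $M=\{0,\infty\}$, with $\eps=1/2$, $\bigC=\{0,1,2,\dots\}$ and $\rho(n)=\infty$ for $n\geq1$. This example is all that is needed for (Q1).

We fix a model until the end of Section \ref{sec:simple}. Every non-zero $B$-module $R$ satisfies
\begin{equation}\label{eq:large}
\rho[R]\neq0,\quad\text{and}\quad\tau[R]>\eps\ \text{ for some tracial state }\tau.
\end{equation}
Indeed, every $B$-module is a summand of a multiple of $R$, so $\rho[R]=0$ would give $M=0$ by conicality. If $\tau[R]\leq\eps$ for all $\tau$, then $-[R]\in\bigC$, and conicality would give $\rho[R]=0$.

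\subsection{Dilation to full families}

Choose a sequence $(P_j,Q_j)_{j\geq1}$ that lists, up to isomorphism, all pairs of non-zero $B$-modules with $\rho[P_j]=\rho[Q_j]$. Let $\bigA$ be the universal unital $C^*$-algebra generated by a unital image of $B$ and the entries of unitaries
\[
U_j:P_j\to Q_j,\qquad j\geq1.
\]
We think of $j$ as a color. If $B$ were the algebra of a finite set of vertices, $Q_j$ a vertex, and $P_j$ the sum of the sources of the edges of color $j$ that it receives, then unitarity of $U_j$ would be the full Cuntz-Krieger relation.

Modules with the same value of $\rho$ become isomorphic over $\bigA$. Every quotient $A$ of $\bigA$ therefore carries a homomorphism
\[
\iota:M\to\bigV(A),\qquad\rho[R]\mapsto\text{the class of }R\text{ over }A.
\]

\begin{Dn}
A \emph{partial family} $\omega=(W_j,k_j)_{j\geq1}$ consists of contractive $B$-maps $W_j:P_j\to Q_j$ and positive $B$-maps $k_j:P_j\to P_j$ such that
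\[
W_j^*W_jk_j=k_j,\qquad d(k_j)<\eps/2,
\]
and $k_j=0$ for all but finitely many $j$. We let $\bigA_\omega$ be the quotient of $\bigA$ by the relations $U_jk_j=W_jk_j$.
\end{Dn}

Thus $U_j$ is prescribed on the range of $k_j$ and is otherwise free. The following is our version of the dilation in \cite{DS}.

\begin{Pn}\label{Pn:dilation}
Let $\omega$ be a partial family and $\sigma$ a unital representation of $B$ on a separable space $\bigH$. For each $j$, suppose that finitely many vectors $y_{j,a}\in P_j(\bigH)$ and $z_{j,a}\in Q_j(\bigH)$ satisfy
\[
\langle y_{j,a},y_{j,b}\rangle=\langle z_{j,a},z_{j,b}\rangle\quad\text{and}\quad k_jy_{j,a}=k_jW_j^*z_{j,a}.
\]
Then there is a representation $\pi$ of $\bigA_\omega$ such that $\sigma$ is a direct summand of $\pi|_B$ and $\pi(U_j)y_{j,a}=z_{j,a}$. In particular, $\bigA_\omega$ contains $B$.
\end{Pn}

\begin{proof}
By \eqref{eq:large}, for each $j$ there are tracial states $\tau_j,\tau_j'$ with $\tau_j[P_j]>\eps$ and $\tau_j'[Q_j]>\eps$. Let $\bigH'$ be the sum of infinitely many copies of the GNS spaces of all these traces, and put $\widetilde\bigH=\bigH\oplus\bigH'$. By our assumptions, the formula
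\[
k_j\eta+\sum_ac_ay_{j,a}\longmapsto W_jk_j\eta+\sum_ac_az_{j,a},\qquad\eta\in P_j(\widetilde\bigH),
\]
preserves inner products. It therefore defines a partial isometry from $P_j(\widetilde\bigH)$ to $Q_j(\widetilde\bigH)$.

Since $d(k_j)<\eps$, neither $k_j$ nor $W_jk_j$ has dense range in the GNS representation of the relevant trace. The initial and final spaces of our partial isometry thus have separable infinite dimensional complements, and we may extend it to a unitary. Doing this for each $j$ defines $\pi$. The last assertion follows because $B$ is simple.
\end{proof}

\section{Pencils and projections}\label{sec:pencils}

Throughout this section $\omega$ is a fixed partial family, and maps are over $\bigA_\omega$ unless they are called $B$-maps. Given a $B$-module $K$ and a finitely supported sequence of multiplicities $m=(m_j)$, put
\[
P=\bigoplus_j\mathbb C^{m_j}\otimes P_j,\qquad Q=\bigoplus_j\mathbb C^{m_j}\otimes Q_j,\qquad E=K\oplus P\oplus Q.
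\]
We write $U=\bigoplus_j1\otimes U_j$, and define $W$ and $k$ in the same way. A \emph{pencil} is a $B$-map $T:E\to Z$ into a $B$-module $Z$. Its \emph{operator} is
\[
L_T:K\oplus P\to Z,\qquad L_T(x,y)=T(x,y,Uy).
\]
Pencils with the same source can be stacked in a column. Pencils with the same target can be placed in a row, by adding their multiplicities. We will often specify a pencil by a formula for its operator, and call it (left) invertible when its operator is.

A tuple $X=(X_j)$ of Hermitian $m_j\times m_j$ matrices acts on $P$ and $Q$ through the first tensor factors. Define $B$-maps on $E$ by
\[
J_X(x,y,z)=(0,Xy,-Xz)\quad\text{and}\quad\Delta(x,y,z)=k(y-W^*z).
\]

\begin{Dn}
A \emph{certificate} for a pencil $T$ is a tuple $X$ such that $T^*T+J_X+\lambda\Delta^*\Delta>0$ for some $\lambda\geq0$.
\end{Dn}

The certificates for $T$ form a convex set, and being a certificate is an open condition on the pair $(T,X)$. We call $X$ \emph{non-singular} if every $X_j$ is invertible.

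\begin{Pn}\label{Pn:certificate}
Every left invertible pencil has a certificate.
\end{Pn}

\begin{proof}
Suppose that $T$ has none. The convex set of elements $T^*T+J_X+\lambda\Delta^*\Delta$ then misses the open cone of positive invertible $B$-maps on $E$. By the Hahn-Banach theorem, some state $\varphi$ on the algebra of $B$-maps on $E$ is non-positive on this set. As $X$ and $\lambda\geq0$ are arbitrary,
\[
\varphi(T^*T)=\varphi(\Delta^*\Delta)=\varphi(J_X)=0\quad\text{for all }X.
\]
By the GNS construction, $\varphi$ is the state of a unit vector $(x,y,z)\in E(\bigH)$ for a separable representation of $B$. Then $T(x,y,z)=0$ and $ky=kW^*z$. The equalities $\varphi(J_X)=0$ say that, for each $j$, the $m_j$ coordinates of $y$ in $P_j(\bigH)$ and those of $z$ in $Q_j(\bigH)$ have the same Gram matrix.

Proposition \ref{Pn:dilation} now gives a representation $\pi$ of $\bigA_\omega$ with $\pi(U)y=z$. Hence $\pi(L_T)(x,y)=0$. Since $\|y\|=\|z\|$, we have $(x,y)\neq0$, so $L_T$ is not left invertible.
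\end{proof}

Given $X$, let $P^\pm\subseteq P$ and $Q^\pm\subseteq Q$ correspond to its strictly positive and strictly negative eigenvalues. Put
\[
E_X=K\oplus P^-\oplus Q^+\quad\text{and}\quad\mu(X)=[Z]-[E_X]\in K_0(B).
\]
For $C$ on the line segment from $U$ to $W$, define
\[
\Gamma_C:E_X\to E,\qquad\Gamma_C(x,y,z)=(x,\ y+C^*z,\ Cy+z).
\]
We claim that
\begin{equation}\label{eq:Gamma}
\Gamma_C^*\Gamma_C\geq1,\qquad\Gamma_C^*J_X\Gamma_C\leq0,\qquad\Delta\Gamma_C=0.
\end{equation}
The map $C$ is a contraction that commutes with $X$. The first relation holds because $C^*z\in P^+$ and $Cy\in Q^-$. The second holds because
\[
\Gamma_C^*J_X\Gamma_C=0\oplus X(1-C^*C)|_{P^-}\oplus\big({-X}(1-CC^*)\big)|_{Q^+}.
\]
For the third, $Ck=Wk$ gives $k(1-C^*C)k=0$, and hence $C^*Wk=C^*Ck=k$. Thus $kC^*=kW^*$ and $kW^*C=k$, as required.

\begin{Pn}\label{Pn:cokernel}
Let $X$ be a non-singular certificate for $T$. Then $T\Gamma_C$ is left invertible for all $C$ as above, and so is $L_T$. The cokernel of $L_T$ is isomorphic over $\bigA_\omega$ to a $B$-module $N$ with $[N]=\mu(X)$.
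\end{Pn}

\begin{proof}
Compressing the certificate inequality by $\Gamma_C$ and using \eqref{eq:Gamma} gives $(T\Gamma_C)^*(T\Gamma_C)>0$. As $X$ is non-singular, $\Omega(x,y,z)=(x,y+U^*z)$ is a unitary from $E_X$ onto $K\oplus P$, and $T\Gamma_U=L_T\Omega$. So $L_T$ has the same cokernel as $T\Gamma_W$, up to isomorphism. The latter is a left invertible $B$-map, and its cokernel $N$ satisfies $N\oplus E_X\cong Z$ over $B$.
\end{proof}

The class $\mu(X)$ depends on the certificate, but we will see that its image in $M$ does not. In order to control a hereditary subalgebra as well, we allow one extra row of small rank. Fix a non-zero $g\in B_+$ with $d(g)\leq\eps/2$. Call a pair of pencils $T:E\to Z$ and $T':E\to B$ \emph{admissible} if the column $(T,gT')$ is a left invertible pencil. A certificate for the pair means a certificate for this column. We still define $\mu(X)=[Z]-[E_X]$, so the extra row is not counted.

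\begin{Pn}\label{Pn:index}
Let $(T,T')$ be admissible. Then $\mu(X)\in\bigC$ for every non-singular certificate $X$, and $\theta(T,T'):=\rho(\mu(X))$ does not depend on $X$. Moreover, the following hold:
\begin{enumerate}
\item[(a)] $\theta$ is constant along paths of admissible pairs with fixed $K$, $m$ and $Z$;
\item[(b)] adding to $T$ a zero row with target $N$ adds $\rho[N]$ to $\theta$;
\item[(c)] if $T$ is invertible, then $\theta(T,0)=0$ and all certificates for $T$ are non-singular.
\end{enumerate}
\end{Pn}

\begin{proof}
If $X$ is a non-singular certificate, then by \eqref{eq:Gamma} the column $(T\Gamma_W,gT'\Gamma_W)$ is left invertible over $B$. Hence $1_{E_X}\precsim1_Z\oplus g$. It follows that $\tau(\mu(X))\geq-d(g)$ for all $\tau$, so $\mu(X)\in\bigC$.

Next let $X$ be a certificate with one dimensional kernel, spanned by $\xi\in\mathbb C^{m_j}$. Extend $\Gamma_W$ to a map $\Gamma$ on
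\[
E'=E_X\oplus(\xi\otimes P_j)\oplus(\xi\otimes Q_j)
\]
by letting it be the inclusion on the last two summands. We still have $\Gamma^*\Gamma\geq1$ and $\Gamma^*J_X\Gamma\leq0$, so the column $(T\Gamma,gT'\Gamma,\Delta\Gamma)$ is left invertible over $B$. Its last entry factors through a single copy of $k_j$. Therefore $1_{E'}\precsim1_Z\oplus g\oplus k_j$, and the element $c=[Z]-[E']$ satisfies $\tau(c)\geq-\eps$ for all $\tau$. Thus $c\in\bigC$.

For non-singular $X'$ near $X$, the class $\mu(X')$ is $c+[P_j]$ or $c+[Q_j]$, according as the zero eigenvalue has become positive or negative. In both cases
\begin{equation}\label{eq:wall}
\rho(\mu(X'))=\rho(c)+\rho[P_j].
\end{equation}
So $\rho\circ\mu$ extends from the non-singular certificates to a locally constant function on the set of certificates with kernel of dimension at most one. This set is connected, since it is obtained from an open convex set by removing a closed finite union of submanifolds of codimension at least two. Hence $\theta$ is well defined.

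Part (a) holds because a non-singular certificate persists under small perturbations of the pair. Part (b) holds because zero rows do not affect certificates. In (c), the module $N$ of Proposition \ref{Pn:cokernel} vanishes, so $\mu(X)=0$ for all non-singular certificates. A singular certificate could be perturbed to one with one dimensional kernel. Then \eqref{eq:wall} and conicality would give $\rho[P_j]=0$, contrary to \eqref{eq:large}.
\end{proof}

Pencils suffice for the study of arbitrary maps. Call $\sigma:R\to R'$ \emph{realizable} if $\sigma=L_1L_0^{-1}\beta$, where $L_0:S\to Z_0$ and $L_1:S\to R'$ are operators of pencils with the same source $S=K\oplus P$, the map $L_0$ is invertible, and $\beta:R\to Z_0$ is a $B$-map.

\begin{Pn}\label{Pn:realize}
The realizable maps between any two $B$-modules are dense in the maps over $\bigA_\omega$.
\end{Pn}

\begin{proof}
Every $B$-map is realizable, with $m=0$. So are $U_j$ and $U_j^*$, with $(L_0,L_1)=(1,U_j)$ and $(U_j,1)$ respectively. A sum is realized by taking the direct sum of the $L_0$'s, the row of the $L_1$'s and the column of the $\beta$'s. A product $\sigma'\sigma$ is realized on $S\oplus R'\oplus S'$ by
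\begin{gather*}
L_0''(s,y,s')=(L_0s,\ y-L_1s,\ L_0's'-\beta'y),\\
L_1''(s,y,s')=L_1's',\qquad\beta''x=(\beta x,0,0).
\end{gather*}
Sums of products of $B$-maps and the maps $U_j,U_j^*$ are dense.
\end{proof}

\begin{Tm}\label{Tm:monoid}
For every partial family $\omega$, the map $\iota:M\to\bigV(\bigA_\omega)$ is an isomorphism. Moreover, if $R$ is a non-zero $B$-module, there is no map $\sigma':R\to B$ over $\bigA_\omega$ for which $g\sigma'$ is left invertible.
\end{Tm}

\begin{proof}
We prove injectivity and the last assertion together. Let
\[
(\sigma,\sigma')=(L_1,L_1')L_0^{-1}\beta:R\to R'\oplus B
\]
be a realizable map such that the column $(\sigma,g\sigma')$ is left invertible. For $0\leq t\leq1$, define pencils on $R\oplus S$, with targets $R\oplus R'\oplus Z_0$ and $B$, by
\[
L_{T_t}(x,s)=\big(tx,\ (1-t)L_1s,\ L_0s-\beta x\big),\qquad L_{T_t'}(x,s)=(1-t)L_1's.
\]
The change of variable $s\mapsto s+L_0^{-1}\beta x$ makes the column $(L_{T_t},gL_{T_t'})$ block triangular. Its diagonal blocks are $L_0$ and the left invertible column $(t,(1-t)\sigma,(1-t)g\sigma')$. So every pair $(T_t,T_t')$ is admissible.

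At $t=1$ we have an invertible pencil together with a zero row with target $R'$. At $t=0$ we have a zero row with target $R$, together with the pencil
\begin{equation}\label{eq:linearization}
(x,s)\longmapsto(L_1s,\ L_0s-\beta x)
\end{equation}
and the extra row $T_0'$. If $\theta_0$ is the value of $\theta$ on the latter pair, Proposition \ref{Pn:index} gives
\[
\rho[R']=\rho[R]+\theta_0.
\]

Suppose that $R\cong R'$ over $\bigA_\omega$. By Proposition \ref{Pn:realize}, we may take $\sigma$ invertible and $L_1'=0$. Then \eqref{eq:linearization} is invertible, so $\theta_0=0$ and $\rho[R]=\rho[R']$. This proves injectivity. Suppose instead that $g\sigma'$ is left invertible. We may assume that $\sigma'$ is realizable and take $R'=0$. Conicality then gives $\rho[R]=0$, so $R=0$.

We next show that $K_0(B)\to K_0(\bigA_\omega)$ is onto. By Bott periodicity, a loop of isomorphisms between two fixed modules has a class in $K_0$. This class is natural in the algebra, invariant under homotopy, additive under compositions and direct sums, and zero on constant loops. If $r$ is a projection on $B^n$ over $\bigA_\omega$, the loop $1+(\zeta-1)r$, $\zeta\in\mathbb T$, has class $[r]$.

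Choose a realizable $r'=L_1L_0^{-1}\beta$ with $\|r-r'\|<1/2$, and define pencils $T_\zeta$ with operators
\[
\begin{bmatrix}1&(\zeta-1)L_1\\-\beta&L_0\end{bmatrix}
=\begin{bmatrix}1&(\zeta-1)L_1L_0^{-1}\\0&1\end{bmatrix}
\begin{bmatrix}1+(\zeta-1)r'&0\\0&L_0\end{bmatrix}
\begin{bmatrix}1&0\\-L_0^{-1}\beta&1\end{bmatrix}.
\]
The factorization shows that $L_{T_\zeta}$ is a loop of isomorphisms of class $[r]$. By Proposition \ref{Pn:certificate}, convexity and a partition of unity, there is a continuous choice of certificates $X_\zeta$. They are non-singular by Proposition \ref{Pn:index}(c).

Complex vector bundles on the circle are trivial. So there is a loop $v_\zeta\in\prod_j\mathrm U(m_j)$ that carries the positive and negative spectral subspaces of $X_1$ to those of $X_\zeta$. Let $v_\zeta$ act on $P$ and $Q$, and as the identity on $K$. Form $\Gamma_C$ and $\Omega$ using $X_1$. Proposition \ref{Pn:cokernel}, applied to $X_\zeta$, shows that $T_\zeta v_\zeta\Gamma_C$ is left invertible for every $C$ between $U$ and $W$. For $C=U$ it equals $L_{T_\zeta}v_\zeta\Omega$, so it is invertible for every $C$. For $C=W$ it is a loop of invertible $B$-maps. As $v_\zeta$ is also a loop of $B$-maps, $[r]$ lies in the image of $K_0(B)$.

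It follows that $r\oplus R\cong R'$ over $\bigA_\omega$ for some $B$-modules $R$ and $R'$, after adding a free module to both if necessary. Thus the range of $r$ is isomorphic to the cokernel of a left invertible map $\sigma:R\to R'$, which we may assume is realizable. The pencil \eqref{eq:linearization} is left invertible with an isomorphic cokernel. By Propositions \ref{Pn:certificate} and \ref{Pn:cokernel}, this cokernel comes from a $B$-module. Hence $\iota$ is onto.
\end{proof}

\section{Simple quotients}\label{sec:simple}

Let $\bigK$ be the algebra of compact operators, and let $\|\cdot\|_\omega$ denote the seminorm on $\bigA\otimes\bigK$ that comes from $\bigA_\omega\otimes\bigK$.

By a \emph{polynomial} we mean a finite sum of products of $B$-maps and variables $Y_j:P_j\to Q_j$ or their adjoints, where each product has source and target $B$. The values of polynomials at $U=(U_j)$ are dense in $\bigA$. We first observe that contractions in a representation can be imitated inside $B$.

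\begin{Pn}\label{Pn:imitate}
Let $s$ be a self-adjoint polynomial. Suppose that $s(Y)\not\leq1/2$ for some contractions $Y_j:P_j(\bigH)\to Q_j(\bigH)$ in a separable representation of $B$. Then $s(Y)\not\leq1/2$ for some contractive $B$-maps $Y_j$.
\end{Pn}

\begin{proof}
As $B$ is simple, unital and infinite dimensional, its unital representations are faithful and contain no non-zero compact operators. By Voiculescu's theorem \cite{Voiculescu}, the given representation is approximately unitarily equivalent to an irreducible one. Conjugating the $Y_j$ and compressing them to the appropriate subspaces changes the norm of $(s(Y)-1/2)_+$ arbitrarily little. So we may assume that the representation is irreducible. By Kaplansky's density theorem, each $Y_j$ is then a strong-$*$ limit of contractive $B$-maps, and $s$ is strong-$*$ continuous on bounded sets.
\end{proof}

\begin{Pn}\label{Pn:full}
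Let $\omega=(W_j,k_j)$ be a partial family, let $x\in\bigA$ satisfy $\|x\|_\omega>0$, and let $\delta>0$. Then there is a partial family $\omega'$ such that $x$ generates $\bigA_{\omega'}$ as an ideal and
\[
\|(U_j-W_j)k_j\|_{\omega'}\leq\delta\quad\text{for all }j.
\]
\end{Pn}

\begin{proof}
Assume that $\|x\|_\omega=1$, and choose a polynomial $f$ with $\|x-f(U)\|<1/10$. We consider only the finitely many $j$ that occur in $f$ or have $k_j\neq0$. For the remaining $j$, the new family will be zero.

For each occurrence of a variable in a monomial of $f$, let $t$ be the product of the factors to its right. Let $n$ be the number of occurrences. Choose $L\geq1$ that bounds, on all tuples of contractions, the norms of $f$ and of the products to the left and to the right of each occurrence. Choose $0<\gamma<1$ with
\[
nL(2\gamma^{1/2}+\gamma L+\gamma)\leq1/10.
\]
Define a polynomial $D$ by adding a term $t^*(1-Y_j^*Y_j)t$ for each occurrence of $Y_j$, and a term $t^*(1-Y_jY_j^*)t$ for each occurrence of $Y_j^*$. These terms are positive on contractions and vanish on unitaries.

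We first imitate $U$ inside $B$, while keeping almost all of the old prescription. Put $\widetilde k_j=(k_j-\delta/2)_+$ and $h_j=\min(1,2k_j/\delta)$, and set
\[
C_j(Y)=W_jh_j+(1-W_jh_jW_j^*)^{1/2}\,Y_j\,(1-h_j)^{1/2}.
\]
If $Y_j$ is a contraction, then so is $C_j(Y)$. Indeed, it is the product of a co-isometric row, the matrix $1\oplus Y_j$, and an isometric column. We have $C_j(Y)\widetilde k_j=W_j\widetilde k_j$. In $\bigA_\omega$ we have $U_jh_j^{1/2}=W_jh_j^{1/2}$, and therefore $C_j(U)=U_j$. Consequently the polynomial
\[
s(Y)=f(C(Y))^*f(C(Y))-L^2\gamma^{-2}D(C(Y))
\]
satisfies $s(U)=f(U)^*f(U)\not\leq1/2$ in $\bigA_\omega$. Proposition \ref{Pn:imitate} gives contractive $B$-maps $Y_j$ with $s(Y)\not\leq1/2$. From now on $C_j=C_j(Y)$, and each $t$ is evaluated at $C=(C_j)$.

In the hereditary subalgebra of $B$ generated by $(s(Y)-1/2)_+$, choose $e\geq0$ of norm one such that $d(k_j)+n\,d(e)<\eps/2$ for all $j$. Then $e\,s(Y)\,e\geq e^2/2$, which gives
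\begin{equation}\label{eq:e}
e\,f(C)^*f(C)\,e\geq e^2/2\quad\text{and}\quad\|eD(C)e\|\leq\gamma^2.
\end{equation}
Put $y=te$ for an occurrence of $Y_j$, and $y=C_j^*te$ for an occurrence of $Y_j^*$. In both cases $y$ is a $B$-map from $B$ to $P_j$ with $\|y\|\leq L$. By \eqref{eq:e},
\begin{equation}\label{eq:y}
\|(1-C_j^*C_j)^{1/2}y\|\leq\gamma,
\end{equation}
and in the second case also $\|te-C_jy\|\leq\gamma$.

We now prescribe $U_j$ on these finitely many maps $y$, after a small correction. By functional calculus in $C_j^*C_j$, define
\[
W_j'=C_j\max(C_j^*C_j,\,1-\gamma)^{-1/2},\qquad\chi_j=\big(1-\gamma^{-1}(1-C_j^*C_j)\big)_+ .
\]
Then $W_j'$ is a contraction, $\|W_j'-C_j\|\leq\gamma$, and $W_j'^*W_j'\chi_j=\chi_j$. The contraction $C_j$ is isometric on the range of $\widetilde k_j$, so $C_j^*C_j\widetilde k_j=\widetilde k_j$. Hence $W_j'\widetilde k_j=W_j\widetilde k_j$ and $W_j'^*W_j'\widetilde k_j=\widetilde k_j$. Put
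\[
k_j'=\widetilde k_j+\sum_y\chi_jyy^*\chi_j,
\]
where the sum is over the occurrences of $Y_j$ and $Y_j^*$. Then $W_j'^*W_j'k_j'=k_j'$ and $d(k_j')\leq d(k_j)+n\,d(e)<\eps/2$. So $\omega'=(W_j',k_j')$ is a partial family.

In $\bigA_{\omega'}$, the map $U_j-W_j'$ annihilates $k_j'$, and hence each of its positive summands. Therefore
\[
U_j\widetilde k_j=W_j\widetilde k_j\quad\text{and}\quad U_j\chi_jy=W_j'\chi_jy.
\]
The first equality gives $\|(U_j-W_j)k_j\|_{\omega'}\leq2\|k_j-\widetilde k_j\|\leq\delta$. To use the second, note that $1-\chi_j\leq\gamma^{-1/2}(1-C_j^*C_j)^{1/2}$, and that both sides are functions of $C_j^*C_j$. So \eqref{eq:y} gives $\|(1-\chi_j)y\|\leq\gamma^{1/2}$, and thus
\[
\|(U_j-C_j)y\|_{\omega'}\leq2\gamma^{1/2}+\gamma L.
\]
For an occurrence of $Y_j^*$, it follows that
\[
\|(U_j^*-C_j^*)te\|_{\omega'}=\|te-U_jy\|_{\omega'}\leq2\gamma^{1/2}+\gamma L+\gamma.
\]
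Telescoping each monomial of $f$, we obtain $\|(f(U)-f(C))e\|_{\omega'}\leq1/10$. Hence $\|(x-f(C))e\|_{\omega'}\leq1/5$.

Suppose that $x$ vanishes in a non-zero quotient of $\bigA_{\omega'}$. The simple algebra $B$ embeds isometrically in this quotient, so $\|f(C)e\|\leq1/5$. This contradicts \eqref{eq:e}, since $\|e\|=1$.
\end{proof}

We will iterate this proposition and pass to a limit. We use two standard facts. A self-adjoint $b$ with $\|b^2-b\|<1/10$ lies within $1/5$ of a projection. Projections $p$ and $q$ are equivalent whenever $\|s^*s-p\|<1/2$ and $\|ss^*-q\|<1/2$ for some $s$.

\begin{Tm}\label{Tm:simple}
There is a simple non-zero quotient $A$ of $\bigA$ such that $\iota:M\to\bigV(A)$ is an isomorphism and $\overline{gAg}$ contains no non-zero projection.
\end{Tm}

\begin{proof}
A \emph{condition} will be an inequality $\|y\|<c$ with $y\in\bigA\otimes\bigK$. Suppose that $\|\cdot\|_\omega$ satisfies finitely many conditions. Each element $y$ involved is the sum of an element of norm less than $c$ and an element of the algebraic ideal generated by the entries of the maps $(U_j-W_j)k_j$. So if $\delta$ is small enough, the family $\omega'$ in Proposition \ref{Pn:full} satisfies the same conditions.

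Choose the following three sequences:
\begin{enumerate}
\item[(i)] $(y_n)$, dense in $\bigA\otimes\bigK$;
\item[(ii)] $(b_n)$, dense in the self-adjoint part of $\bigA\otimes\bigK$, with each term repeated infinitely often;
\item[(iii)] $(x_n)$, listing infinitely often each element $(a-1/2)_+$, where $a$ ranges over a countable dense subset of $\bigA_+$.
\end{enumerate}
We construct partial families $\omega_n$ and a growing finite list of conditions, all satisfied by the current family. Begin with the zero family and the empty list. Given $\omega_n$, proceed as follows.

First, add the conditions $\|y_i\|<\|y_i\|_{\omega_n}+2^{-n}$ for $i\leq n$.

Second, suppose that $\|b_n^2-b_n\|_{\omega_n}<1/10$. By Theorem \ref{Tm:monoid}, there are a projection $p\in B\otimes\bigK$ and an element $s\in\bigA\otimes\bigK$ such that $\omega_n$ satisfies
\begin{equation}\label{eq:witness}
\|s^*s-p\|<1/4\quad\text{and}\quad\|ss^*-b_n\|<1/4.
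\end{equation}
In this case, add these two conditions.

Third, if $\|x_n\|_{\omega_n}=0$, put $\omega_{n+1}=\omega_n$. Otherwise, use Proposition \ref{Pn:full} to find $\omega_{n+1}$ that satisfies the current list and makes $x_n$ full. Then add a condition of the form $\|1-\sum_la_lx_na_l'\|<1/2$ that $\omega_{n+1}$ satisfies.

The first step gives $\limsup_m\|y_i\|_{\omega_m}\leq\|y_i\|_{\omega_n}+2^{-n}$ for all $n\geq i$. Hence $\lim_n\|y\|_{\omega_n}$ exists for each $y=y_i$, and by density for all $y$. The limit is a $C^*$-seminorm, so it is the quotient seminorm of $A\otimes\bigK$ for a quotient $A$ of $\bigA$. We have $A\neq0$, since $\|1\|_{\omega_n}=1$ for all $n$. Every listed condition holds in $A\otimes\bigK$ with $\leq$ in place of $<$. Conversely, any condition that holds in $A\otimes\bigK$ holds for $\omega_n$ when $n$ is large.

A non-zero ideal of $A$ contains a positive element of norm one. It therefore contains the non-zero image of one of the elements $x=(a-1/2)_+$ in (iii). For some large $n$ we have $x_n=x$ and $\|x\|_{\omega_n}>0$. The third step then shows that the ideal contains an invertible element. Thus $A$ is simple.

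Let $r\in A\otimes\bigK$ be a projection, and choose a term $b$ of (ii) whose image lies within $1/20$ of $r$. For some large $n$ we have $b_n=b$ and $\|b^2-b\|_{\omega_n}<1/10$. By \eqref{eq:witness}, $r$ is equivalent to a projection over $B$. So $\iota$ is onto.

If two projections over $B$ are equivalent over $A$, this is witnessed by two conditions. They are then equivalent over $\bigA_{\omega_n}$ for large $n$, and Theorem \ref{Tm:monoid} shows that $\iota$ is injective.

Finally, suppose that $\overline{gAg}$ contains a non-zero projection. Its range is isomorphic over $A$ to a non-zero $B$-module $R$. So there is a map $\sigma':R\to B$ over $\bigA$ such that $\|\sigma'^*g^2\sigma'-1_R\|<1$ over $A$. The same inequality holds over $\bigA_{\omega_n}$ for large $n$, contrary to Theorem \ref{Tm:monoid}.
\end{proof}

\section{The range of the Murray-von Neumann monoid}\label{sec:range}

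It remains to find a model for an arbitrary simple conical monoid. Recall that an ordered abelian group $(G,G^+)$ satisfies $G=G^+-G^+$ and $G^+\cap-G^+=\{0\}$. It is \emph{simple} if every non-zero positive element is an order unit. It is \emph{weakly unperforated} if $nc\in G^+\setminus\{0\}$ with $n\geq1$ implies $c\in G^+$.

We use the following case of Elliott's range theorem \cite{Elliott} (see also \cite{Rordam-book}). Every countable, simple, weakly unperforated ordered group with an order unit is isomorphic to $(K_0(B),K_0(B)^+,[1])$ for a simple separable unital $C^*$-algebra $B$ such that every state on $K_0(B)$ is induced by a tracial state.

\begin{Pn}\label{Pn:model}
Let $M$ be a countable simple conical monoid and let $0\neq u\in M$. Then $M$ has a model with $\rho[1_B]=u$.
\end{Pn}

\begin{proof}
List the non-zero elements of $M$ in an infinite sequence $u=u_1,u_2,\dots$, allowing repetitions. By simplicity, there are integers $N_i\geq1$ and elements $r_i,s_i\in M$ with
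\[
N_iu_i=u+r_i\quad\text{and}\quad N_iu=u_i+s_i.
\]
Let $G=\bigoplus_{i\geq1}\mathbb Z$, with basis $(e_i)$. Put $\eta_i=2^{-i}/N_i$ and
\[
w(c)=\sum_i\eta_ic(i),\qquad\varphi_i(c)=c(i)+\tfrac12\eta_iw(c),
\]
and define
\begin{align*}
G^+&=\{0\}\cup\{c:\varphi_i(c)>0\text{ for all }i\},\\
\bigC&=\{c:c(i)+\eta_iw(c)\geq0\text{ for all }i\}.
\end{align*}
Taking $i$ outside the support of $c$, we see that $w>0$ on $G^+\setminus\{0\}$ and $w\geq0$ on $\bigC$. Each $e_i$ belongs to $G^+$, so $(G,G^+)$ is an ordered group, and it is clearly weakly unperforated. For $0\neq c\in G^+$ and $c'\in G$, the inequalities $\varphi_i(nc-c')>0$ reduce to finitely many, and these hold for large $n$. So $(G,G^+)$ is simple.

Let $B$ realize $(G,G^+,e_1)$ as in Elliott's theorem. It is infinite dimensional, because $G$ is not finitely generated. We check part (2) of Definition \ref{Dn:model} with $\eps=1/4$. Suppose that $\tau(c)\geq-1/4$ for all tracial states. Since $\varphi_i/\varphi_i(e_1)$ is a state and $\varphi_i(e_1)\leq2$, we have $\varphi_i(c)\geq-1/2$. If $c(i)\leq-1$, it follows that
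\[
\eta_iw(c)\geq-2c(i)-1\geq-c(i).
\]
Thus $w(c)\geq0$ whether or not $c$ has a negative coordinate, and $c\in\bigC$.

We now define $\rho$. For $f,n\in G$ with non-negative coordinates, put
\[
\operatorname{cap}(f)=\sum_i\lfloor f(i)/N_i\rfloor\quad\text{and}\quad|n|=\sum_iN_in(i).
\]
When $\operatorname{cap}(f)\geq|n|$, choose integers $\alpha_i\geq0$ with $N_i\alpha_i\leq f(i)$ and $\sum_i\alpha_i=|n|$, and set
\[
\psi(f,n)=\sum_i\Big((f(i)-N_i\alpha_i)u_i+\alpha_ir_i+n(i)s_i\Big)\in M.
\]
Any two choices of $\alpha$ are connected by moving one unit at a time from an index $i$ to an index $l$. Such a move does not change the sum, because
\[
r_i+N_lu_l=r_i+u+r_l=N_iu_i+r_l.
\]
So $\psi$ is well defined. Adding the choices of $\alpha$ shows that it is additive. Moreover, if $h$ has non-negative coordinates, then
\begin{equation}\label{eq:cancel}
\psi(f+h,n+h)=\psi(f,n)\quad\text{whenever }\operatorname{cap}(f)\geq|n|+|h|.
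\end{equation}
To see this, compute the left side using $\alpha+\beta$, where $\sum_i\beta_i=|h|$ and $N_i(\alpha_i+\beta_i)\leq f(i)$. Then use the identity
\[
\sum_ih(i)(u_i+s_i)+\sum_i\beta_ir_i=|h|u+\sum_i\beta_ir_i=\sum_iN_i\beta_iu_i.
\]

Write $c=c_+-c_-$ for the coordinatewise positive and negative parts. If $c\in\bigC$, then $c_-(i)\leq\eta_iw(c)$, and $w(c)\leq\max_ic_+(i)/N_i$. Hence
\[
|c_-|\leq w(c)\quad\text{and}\quad\lfloor w(c)\rfloor\leq\operatorname{cap}(c_+).
\]
As $|c_-|$ is an integer, we may define $\rho(c)=\psi(c_+,c_-)$.

For $c,c'\in\bigC$, the integer $|c_-|+|c_-'|$ is at most $w(c+c')$, and so at most $\operatorname{cap}((c+c')_+)$. Applying \eqref{eq:cancel} with $h=c_-+c_-'-(c+c')_-$, we get
\[
\rho(c+c')=\psi(c_++c_+',\,c_-+c_-')=\rho(c)+\rho(c').
\]
Finally $\rho(e_i)=u_i$, so $\rho(G^+)=M$ and $\rho[1_B]=u$.
\end{proof}

Combining Proposition \ref{Pn:model} with Theorem \ref{Tm:simple}, we obtain our main result.

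\begin{Tm}\label{Tm:range}
Let $M$ be an abelian monoid and let $0\neq u\in M$. There is a simple separable unital $C^*$-algebra $A$ with $(\bigV(A),[1])\cong(M,u)$ if and only if $M$ is countable, simple and conical. In this case, $A$ can be chosen to have a non-zero hereditary subalgebra with no non-zero projections.
\end{Tm}

Three choices of $M$ are worth recording. The first answers (Q1).

\begin{Cy}\label{Cy:infinite}
For every countable abelian group $G$, there is a simple separable unital $C^*$-algebra $A$ with $K_0(A)\cong G$ such that every non-zero projection in $A\otimes\bigK$ is properly infinite, but $A$ is not purely infinite. When $G=0$, all non-zero projections in $A\otimes\bigK$ are equivalent.
\end{Cy}

\begin{proof}
Let $M$ be $G$ with a new zero element adjoined. This monoid is simple and conical, its Grothendieck group is $G$, and every $x\in G$ satisfies $x=2x+(-x)$. The hereditary subalgebra in Theorem \ref{Tm:range} shows that $A$ is not purely infinite.
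\end{proof}

The second removes the hypothesis of weak unperforation from the $K_0$ part of Elliott's theorem, with no claim of nuclearity.

\begin{Cy}\label{Cy:K0}
Every non-zero countable simple ordered abelian group with an order unit is isomorphic to $(K_0(A),K_0(A)^+,[1])$ for a simple, separable, unital, stably finite $C^*$-algebra $A$ with cancellation of projections.
\end{Cy}

\begin{proof}
Take $M$ to be the positive cone. It is simple, conical and cancellative, and cancellation implies stable finiteness.
\end{proof}

The third shows that the phenomenon discovered in \cite{Rordam-Acta} can occur in an algebra without non-trivial projections.

\begin{Cy}
For every $n\geq1$, there is a simple separable unital $C^*$-algebra $A$ whose only projections are $0$ and $1$, such that $M_n(A)$ is finite and $M_{n+1}(A)$ is properly infinite.
\end{Cy}

\begin{proof}
Take $M=\{0,1,\dots,n,\infty\}$, where sums exceeding $n$ equal $\infty$, and let $u=1$.
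\end{proof}

\begin{Rk}\em
The algebra $B$ can be taken nuclear, but $A$ is a quotient of an algebra obtained by freely adjoining infinitely many unitaries to $B$. Our argument gives no approximation property for this quotient. It thus leaves open whether Theorem \ref{Tm:range} and Corollary \ref{Cy:infinite} hold within the class of nuclear, or even exact, $C^*$-algebras.
\end{Rk}

\end{document}
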